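\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Corol}{Corollary}
\theoremstyle{definition}
\newtheorem{Note}{Remark}

\newcommand{\eqdf}{\stackrel{\mathrm{\scriptscriptstyle def}}{=}}
\newcommand{\scs}{\operatorname{scs}}
\newcommand{\sds}{\operatorname{sds}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{On reconstructing quasigroups and Steiner triple systems\\
       from their smallest defining sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
(1) We prove that a partial Latin square of order $k$ with fewer than
$\lfloor k^2/4\rfloor$ entries has an even number of completions.
Hence the smallest critical set in a Latin square of order $k$ has exactly
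$\lfloor k^2/4\rfloor$ entries, as conjectured by Nelder, by Mahmoodian,
and by Bate and van Rees.
(2) The number of Latin squares of order $k$ is divisible by
$2^{\lfloor k^2/8\rfloor}$.
(3) If a graph on $v\geq 3$ vertices has a unique decomposition into triangles,
then the decomposition has at most $\lfloor((v-1)^2+4)/8\rfloor$ triangles;
this is sharp for every $v$.
(4) The least size of a defining set of a Steiner triple system of order $v$
is $v^2/24+O(v)$.
\end{abstract}

\section{Introduction}

Let $\Sigma=\{0,\ldots,k-1\}$. A \emph{quasigroup of order $k$} is an operation
$f:\Sigma^2\to\Sigma$ that is bijective in each argument; its value table is a
\emph{Latin square}.

By a \emph{decomposition} of a graph $G$ we mean a partition of its edges into
triangles, and $d(G)$ is the number of decompositions of $G$.
Call the three parts of $K_{k,k,k}$ rows, columns, and symbols.
Then the quasigroups of order $k$ correspond to the decompositions of $K_{k,k,k}$,
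the equality $f(i,j)=s$ giving the triangle on row $i$, column $j$, and symbol $s$.
A \emph{Steiner triple system of order $v$} is a decomposition of $K_v$.

Let $K$ be one of these two graphs and $S$ a set of edge-disjoint triangles in $K$
(for $K=K_{k,k,k}$, a \emph{partial Latin square}).
A \emph{completion} of $S$ is a decomposition of $K$ that includes $S$.
There are $d(K-S)$ completions, where $K-S$ consists of the edges not covered by $S$.
The set $S$ is \emph{defining} if it has exactly one completion, and \emph{critical}
if it is inclusion-minimal with this property.
We write $\scs(k)$ and $\sds(v)$ for the least size of a defining
(equivalently, critical) set in $K_{k,k,k}$ and in $K_v$, respectively.

A related problem appears in the paper of Krotov, Potapov, and Sokolova \cite{KPS}.
They reconstruct a superposition of quasigroups from its values on a `shell',
and they contrast this with \emph{switching}, that is, changing a quasigroup
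on a set that avoids the known values.
In Section~\ref{s:shell} we give a counterpart of their reconstruction formula
for a superposition of linear maps.

In Section~\ref{s:switch} we apply this formula to matrices of indeterminates and find
that every quasigroup can be switched inside every set of more than
$\lceil 3k^2/4\rceil$ cells.

In Section~\ref{s:scs} we conclude that $\scs(k)=\lfloor k^2/4\rfloor$ for all $k$
(Theorem~\ref{th:scs}).
Critical sets were introduced by Nelder \cite{Nelder} in 1977, and defining sets of size
$\lfloor k^2/4\rfloor$ go back to Curran and van Rees \cite{CvR}, see also \cite{CDS}.
That no smaller ones exist was conjectured independently by Nelder,
by Mahmoodian \cite{Mah}, and by Bate and van Rees \cite{BvR};
see \cite{survey,HQ} for the history.
The earlier results known to us are as follows:
\begin{itemize}
\item the conjecture holds for strong critical sets, whose completion is forced
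cell by cell \cite{BvR}, and it holds for $k\leq 8$, see \cite{Bean};
\item $\scs(k)$ is superlinear \cite{Cav} and, moreover, $\scs(k)=\Omega(k^{3/2})$ \cite{CR};
\item $\scs(k)\geq 10^{-4}k^2$ for all sufficiently large $k$ \cite{HQ}.
\end{itemize}

In Section~\ref{s:number} we show that the exponent of $2$ in the number $L_k$ of
Latin squares of order $k$ grows at least quadratically.
Alter \cite{Alter} asked which powers of $2$ divide $R_k\eqdf L_k/(k!\,(k-1)!)$.
McKay and Wanless \cite{MW} proved that $\lfloor k/2\rfloor!$ divides $R_k$;
this and the further divisors found in \cite{SW} give an exponent linear in $k$.

In Section~\ref{s:sts} we find the largest size of a graph on $v$ vertices with a unique
decomposition (Theorem~\ref{th:graph}) and determine $\sds(v)$ up to an additive error of
$v-2$ (Theorem~\ref{th:sts}). Asymptotically, the answer is again one quarter of all the
triples. Defining sets of designs were introduced by Gray \cite{Gray}
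and are surveyed in \cite{survey}.

All proofs are self-contained. The ideas borrowed from other areas are credited in
Remarks~\ref{r:credit} and~\ref{r:strassen}.

\section{On reconstructing a product of matrices}\label{s:shell}

Lemma~1 of \cite{KPS} expresses a superposition of two quasigroups through two of its
retracts and the inverse of their common part.
For a matrix $X$ that factors through an $r$-dimensional space and has an invertible
$r\times r$ corner $X_{11}$, the analogous formula is the familiar
$X_{22}=X_{21}X_{11}^{-1}X_{12}$.
We need a variant in which nothing is assumed about the rank,
while each of two factors has an invertible corner.

Fix $r$ with $0<r<k$. Matrices are indexed by $\Sigma$ and are split into blocks according to
$k=r+(k-r)$. The \emph{shell} is the set of positions $(i,j)$ with $i<r$ or $j\geq r$.
It is the union of the blocks $11$, $12$, and $22$, and it has $k^2-r(k-r)$ positions.

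\begin{Lemma}[reconstruction from the shell]\label{l:shell}
Let $X$ and $Y$ be $k\times k$ matrices over a commutative ring with identity,
and let $X_{11}$ and $Y_{22}$ be invertible. Put
$$
P\eqdf XY,\qquad L\eqdf X_{21}X_{11}^{-1},\qquad M\eqdf Y_{22}^{-1}Y_{21}.
$$
Then
\begin{equation}\label{e:shell}
P_{21}=LP_{11}+P_{22}M-LP_{12}M.
\end{equation}
In particular, all entries of $P$ lie in the ideal generated by its entries on the shell.
\end{Lemma}
\begin{proof}
By the choice of $L$ and $M$,
$$
\begin{pmatrix}-L&I\end{pmatrix}X=\begin{pmatrix}0&*\end{pmatrix},
\qquad
Y\begin{pmatrix}I\\-M\end{pmatrix}=\begin{pmatrix}*\\0\end{pmatrix}.
$$
The product of the right-hand sides is zero.
The product of the left-hand sides is $P_{21}-LP_{11}-P_{22}M+LP_{12}M$.
\end{proof}

We will use the lemma over the ring
\begin{equation}\label{e:ring}
A\eqdf \ZZ[t_1,\ldots,t_N]/(t_1^2,\ldots,t_N^2).
\end{equation}
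This ring is graded by degree, and the square-free monomials form its basis over $\ZZ$.
The elements with zero constant term form an ideal $A_+$, and $A_+^{N+1}=0$.
Hence a square matrix over $A$ whose constant part is the identity matrix is invertible.

\begin{Lemma}[products in an ideal with few generators]\label{l:ideal}
Let $J$ be the ideal generated by $g_1,\ldots,g_c\in A_+$, and let $m\geq c$.
Then all coefficients of a product of $m$ elements of $J$ are divisible by
$2^{\lceil (m-c)/2\rceil}$.
\end{Lemma}
\begin{proof}
An element $g\in A_+$ is a sum of terms each of which has square zero.
In the expansion of $g^e$ only products of $e$ distinct terms survive,
and each of them occurs $e!$ times.
So $g^e$ is divisible by $e!$, and hence by $2^{\lfloor e/2\rfloor}$.

A product of $m$ elements of $J$ is an $A$-linear combination of the elements
$g_1^{e_1}\cdots g_c^{e_c}$ with $e_1+\ldots+e_c=m$. It remains to note that
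$$
\sum_{i=1}^c\lfloor e_i/2\rfloor\geq\sum_{i=1}^c\frac{e_i-1}{2}=\frac{m-c}{2}.
\qedhere
$$
\end{proof}

\section{Switching}\label{s:switch}

\begin{Theorem}\label{th:div}
Let $k\geq 2$ and $c\eqdf\lceil 3k^2/4\rceil=k^2-\lfloor k^2/4\rfloor$.
Let $G$ be a subgraph of $K_{k,k,k}$ with exactly $m$ edges between every two parts,
where $m\geq c$. Then $d(G)$ is divisible by $2^{\lceil (m-c)/2\rceil}$.
\end{Theorem}
\begin{proof}
(*) First we represent $d(G)$ as a coefficient.
Take a variable $x_{is}$ for each edge of $G$ between a row $i$ and a symbol $s$,
and a variable $y_{sj}$ for each edge of $G$ between a symbol $s$ and a column $j$.
Let $A$ be the ring (\ref{e:ring}) in these $2m$ variables.
For the pairs that are not edges of $G$, put $x_{is}\eqdf 0$ and $y_{sj}\eqdf 0$.
Let $E$ be the set of the $m$ pairs $(i,j)$ such that row $i$ and column $j$
are adjacent in $G$, and consider
\begin{equation}\label{e:top}
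\prod_{(i,j)\in E}\ \sum_{s\in\Sigma}x_{is}y_{sj}.
\end{equation}
A term of the expansion corresponds to a choice of a symbol $s(i,j)$ for each $(i,j)\in E$.
The term is nonzero exactly when the $m$ triangles $(i,j,s(i,j))$ lie in $G$ and
are edge-disjoint, i.e., when they form a decomposition of $G$.
Thus (\ref{e:top}) equals $d(G)$ times the product of all $2m$ variables.

(**) Now we add constants so that Lemma~\ref{l:shell} becomes applicable.
Let $r\eqdf\lfloor k/2\rfloor$ and
$$
X\eqdf\begin{pmatrix}I_r&0\\0&0\end{pmatrix}+(x_{is}),\qquad
Y\eqdf\begin{pmatrix}0&0\\0&I_{k-r}\end{pmatrix}+(y_{sj}),\qquad
(p_{ij})\eqdf XY.
$$
The product of the two constant matrices is zero, so every $p_{ij}$ lies in $A_+$.
More exactly, $p_{ij}$ is the sum of a linear form and $\sum_s x_{is}y_{sj}$.
Therefore (\ref{e:top}) is the homogeneous component of degree $2m$ of
$$
\Pi\eqdf\prod_{(i,j)\in E}p_{ij},
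$$
and $d(G)$ is a coefficient of $\Pi$.

(***) The blocks $X_{11}$ and $Y_{22}$ are invertible, since their constant parts
are identity matrices. By Lemma~\ref{l:shell}, all $m$ factors of $\Pi$ lie in
an ideal generated by $k^2-r(k-r)=c$ elements of $A_+$.
Lemma~\ref{l:ideal} completes the proof.
\end{proof}

\begin{Corol}\label{c:compl}
If a partial Latin square of order $k$ has $\lfloor k^2/4\rfloor-t$ entries, where $t\geq1$,
then the number of its completions is divisible by $2^{\lceil t/2\rceil}$.
\end{Corol}
\begin{proof}
If $S$ is such a partial square, then $K_{k,k,k}-S$ has $k^2-|S|=c+t$ edges
between every two parts.
\end{proof}

\begin{Corol}[switching inside a given set]\label{c:switch}
Let $f$ be a quasigroup of order $k$, and let $\Theta\subseteq\Sigma^2$ have
$\lceil 3k^2/4\rceil+t$ elements, where $t\geq 1$.
Then at least $2^{\lceil t/2\rceil}$ quasigroups coincide with $f$ outside $\Theta$.
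\end{Corol}
\begin{proof}
The number of these quasigroups is positive, because $f$ is one of them,
and it is divisible by $2^{\lceil t/2\rceil}$ by Corollary~\ref{c:compl}.
\end{proof}

\begin{Note}\label{r:credit}
The number $\lceil 3k^2/4\rceil$ is the codimension of the variety $XY=0$.
Kopparty, Moshkovitz, and Zuiddam \cite{KMZ} used this codimension, the geometric rank of
matrix multiplication, to prove that Strassen's lower bound \cite{Strassen} on the border
subrank is exact. The coincidence of their number with the conjectured maximum number of
empty cells suggested the proof above.
The step from an odd coefficient to a bound on the codimension is modelled on Fedder's
criterion of $F$-purity \cite{Fedder} in characteristic~$2$.
\end{Note}

\section{Smallest defining sets of quasigroups}\label{s:scs}

The matching upper bound is known \cite{CvR,CDS}.
We prove it in a form that will also serve in Section~\ref{s:sts}.

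\begin{Lemma}[triangles of constant weight]\label{l:sum}
Let the vertices of a graph have real weights, and let $R$ be the set of all its triangles
of total weight $\sigma$. If the triangles of $R$ are edge-disjoint,
then $R$ is the only decomposition of their union.
\end{Lemma}
\begin{proof}
Subtracting $\sigma/3$ from every weight, we may assume that $\sigma=0$.
With $\varphi(a,b)\eqdf (a^2+b^2)/2+2ab$ we have
$$
(a+b+c)^2=\varphi(a,b)+\varphi(b,c)+\varphi(a,c).
$$
So the sum of the squared weights of the triangles in a decomposition equals the sum of
$\varphi$ over the edges and does not depend on the decomposition.
For $R$ this sum is zero. Hence every decomposition of the union consists of triangles
of weight zero; it is a subset of $R$ and so equals $R$.
\end{proof}

\begin{Theorem}\label{th:scs}
For every $k\geq 1$ we have $\scs(k)=\lfloor k^2/4\rfloor$.
\end{Theorem}
\begin{proof}
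(*) By Corollary~\ref{c:compl}, a partial Latin square with fewer than
$\lfloor k^2/4\rfloor$ entries has an even number of completions. So it is not defining.

(**) Put $\sigma\eqdf\lfloor 3(k-1)/2\rfloor$ and $f(i,j)\eqdf(\sigma-i-j)\bmod k$.
Give every row, column, and symbol its own number as the weight.
All triangles of $K_{k,k,k}$ of weight $\sigma$ belong to the decomposition given by $f$,
and they occupy the cells $(i,j)$ with $\sigma-k<i+j\leq\sigma$.
By Lemma~\ref{l:sum}, the values of $f$ in the other cells form a defining set.
Its size is
$$
\binom{\sigma-k+2}{2}+\binom{2k-1-\sigma}{2}.
$$
This is $\binom r2+\binom{r+1}2=r^2$ if $k=2r$, and $2\binom{r+1}{2}=r(r+1)$ if $k=2r+1$.
\end{proof}

\begin{Note}\label{r:strassen}
The quadratic weight in Lemma~\ref{l:sum} is the one that Strassen \cite{Strassen} used to
degenerate the matrix multiplication tensor to a diagonal one.
\end{Note}

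\section{On the number of quasigroups}\label{s:number}

\begin{Prop}\label{p:number}
For $k\geq 2$, the exponent of $2$ in $L_k$ is at least $\frac12\lfloor k^2/4\rfloor$,
and the exponent of $2$ in $R_k$ is greater than $k^2/8-2k$.
\end{Prop}
\begin{proof}
The first claim is Corollary~\ref{c:compl} for the empty partial square.
The second follows because the exponent of $2$ in $k!\,(k-1)!$ is at most $2k-3$.
\end{proof}

\begin{Note}
We do not claim that the constant $1/8$ is best possible.
For example, the exponent of $2$ in $R_{11}$ is $35$ \cite{MW}.
\end{Note}

\section{Steiner triple systems}\label{s:sts}

The edges of $K_v$ do not split into three classes, so the product (\ref{e:top}) is not
available. We replace it by a divided power, a classical construction.
As before, we shift the variables by a constant matrix and use linear relations among
the entries of a matrix product.

\subsection{Graphs with a unique decomposition}

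Call a matrix \emph{alternating} if it is symmetric and has zero diagonal.
In characteristic $2$, if $B$ is symmetric and $C$ is alternating, then
\begin{equation}\label{e:trace}
\tr(BC)=\sum_{i\neq j}B_{ij}C_{ij}=0 .
\end{equation}

\begin{Lemma}\label{l:orbit}
Let $X_0$ be an alternating $v\times v$ matrix over $\FF$ such that
$X_0^2=\varepsilon I$, where $\varepsilon\in\FF$. Put
$$
W\eqdf\{BX_0+X_0B \mid B \text{ is a symmetric $v\times v$ matrix over } \FF\}.
$$
If a graph $G$ with $v$ vertices and $3m>0$ edges has odd $d(G)$, then
$$
2m\leq\binom v2-\dim W .
$$
\end{Lemma}
\begin{proof}
(*) Take a variable $t_e$ for each edge $e=ij$ of $K_v$ (so $t_{ij}=t_{ji}$)
and work in the ring (\ref{e:ring}) reduced modulo $2$.
The partial derivatives $\partial_e$ are well defined on this ring and obey the
Leibniz rule, because squares have zero derivatives in characteristic $2$.
Let $X\eqdf X_0+(t_{ij})$, where $t_{ii}\eqdf0$, and let $g$ be the element
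$$
\sum_{i<j<l}X_{ij}X_{jl}X_{il}
$$
with its constant term removed. Since $X$ is alternating,
\begin{equation}\label{e:grad}
\partial_{ij}g=(X^2)_{ij}\qquad(i\neq j).
\end{equation}
The constant term of the right-hand side is $(X_0^2)_{ij}=0$, so $g$ has no linear terms.
Thus $g$ is a sum of distinct monomials $\mu_1,\ldots,\mu_s$ of degrees $2$ and $3$,
and those of degree $3$ correspond to the triangles of $K_v$.

Let $g_n$ be the $n$th elementary symmetric function of $\mu_1,\ldots,\mu_s$, with $g_0=1$.
The coefficient of $\prod_{e\in G}t_e$ in $g_m$ is $d(G)\bmod 2$. Hence $g_m\neq0$.
Let $h$ be the nonzero homogeneous component of $g_m$ of the least degree. Then
\begin{equation}\label{e:deg}
\deg h\geq 2m .
\end{equation}

(**) By the Leibniz rule, $\partial_e g_m$ is the sum over $a$ of $\partial_e\mu_a$ times
the $(m-1)$th elementary symmetric function of the monomials other than $\mu_a$.
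As $\deg\mu_a\geq2$, we have $\mu_a\,\partial_e\mu_a=0$,
so the words ``other than $\mu_a$'' can be dropped. Therefore
\begin{equation}\label{e:chain}
\partial_e g_m=g_{m-1}\,\partial_e g .
\end{equation}

(***) The matrix $X^3$ is alternating: it is symmetric, and in
$(X^3)_{ii}=\sum_{j\neq l}X_{ij}X_{jl}X_{li}$ the terms $(j,l)$ and $(l,j)$ cancel.
Further, the square of any element of our ring equals the square of its constant term,
so $(X^2)_{ii}=\sum_j X_{ij}^2=(X_0^2)_{ii}=\varepsilon$.
Let $B$ be a symmetric matrix over $\FF$.
Using $(XB)_{ij}=(BX)_{ji}$ and then (\ref{e:trace}), we get
$$
\sum_{i<j}(BX+XB)_{ij}(X^2)_{ij}=\sum_{i\neq j}(BX)_{ij}(X^2)_{ji}
=\tr(BX^3)+\varepsilon\tr(BX)=0 .
$$
Multiply this by $g_{m-1}$. By (\ref{e:grad}) and (\ref{e:chain}), the result is
$$
\sum_{i<j}(BX+XB)_{ij}\,\partial_{ij}g_m=0 .
$$
Taking the homogeneous component of degree $\deg h-1$, we obtain
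\begin{equation}\label{e:inv}
\sum_e w_e\,\partial_e h=0\qquad\text{for all } w\in W.
\end{equation}
Here the matrices from $W$, which are alternating, are viewed as vectors indexed by the edges.

(****) Choose a set $D$ of $\dim W$ edges such that the restriction of $W$ to the
coordinates from $D$ is a bijection onto $\FF^D$.
Let $\mu$ be a monomial of $h$ with the least number of variables from $D$.
Suppose that $\mu$ contains $t_e$ for some $e\in D$.
Apply (\ref{e:inv}) to the vector $w\in W$ that equals $1$ at $e$ and $0$ on $D\setminus\{e\}$.
The monomial $\mu/t_e$ occurs in $\partial_e h$,
so it also occurs in $\partial_{e'}h$ for some $e'\notin D$.
Then $t_{e'}\cdot(\mu/t_e)$ is a monomial of $h$ with fewer variables from $D$,
a contradiction.
Hence $\mu$ has no variables from $D$, and $\deg h\leq\binom v2-\dim W$.
Together with (\ref{e:deg}), this proves the lemma.
\end{proof}

Put
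$$
\tau(v)\eqdf\left\lfloor\frac{(v-1)^2+4}{8}\right\rfloor;
\qquad\text{thus}\qquad
\tau(2n)=\binom n2,\qquad \tau(2n+1)=\left\lceil \frac{n^2}{2}\right\rceil .
$$

\begin{Theorem}\label{th:graph}
Let $v\geq3$. Every graph with $v$ vertices and more than $3\tau(v)$ edges has an even
number of decompositions. There is a graph with $v$ vertices and $3\tau(v)$ edges
that has exactly one decomposition.
\end{Theorem}
\begin{proof}
Let $d(G)$ be odd. Then $G$ has $3m$ edges for some integer $m$, and we may assume $m>0$.
In (*) and (**) we show that $m\leq\tau(v)$.

(*) $v=2n$. Take $n\times n$ blocks and put
$$
X_0\eqdf\begin{pmatrix}0&I\\I&0\end{pmatrix},\qquad
B\eqdf\begin{pmatrix}B_1&B_2\\B_2^T&0\end{pmatrix},
$$
where $B_1$ is symmetric and $B_2$ is arbitrary. Then $X_0^2=I$ and
$$
BX_0+X_0B=\begin{pmatrix}B_2+B_2^T&B_1\\B_1&B_2+B_2^T\end{pmatrix}.
$$
So $\dim W\geq\binom n2+\binom{n+1}2=n^2$,
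and Lemma~\ref{l:orbit} gives $2m\leq n(2n-1)-n^2=n(n-1)$.

(**) $v=2n+1$. The case $v=3$ is trivial, so let $n\geq2$.
Let $r$ be the even one of the numbers $n$ and $n-1$.
Let $C$ be the adjacency matrix of a perfect matching on $r$ vertices;
it is alternating and invertible. Define a $v\times r$ matrix $U$ and a matrix $X_0$ by
$$
U\eqdf\begin{pmatrix}I_r\\I_r\\0\end{pmatrix},\qquad
X_0\eqdf UCU^T=\begin{pmatrix}C&C&0\\C&C&0\\0&0&0\end{pmatrix}.
$$
Then $X_0$ is alternating, and $X_0^2=0$ because $U^TU=0$.
The map $B\mapsto BX_0+X_0B$ is the composition of the linear maps
$$
B\mapsto BUC\qquad\text{and}\qquad Z\mapsto ZU^T+UZ^T,
$$
defined on the symmetric matrices and on the $v\times r$ matrices, respectively.
To find their kernels, take an invertible $Q$ such that $QU$ consists of $I_r$
followed by zero rows.
The first kernel consists of those $B$ for which the symmetric matrix
$(Q^{-1})^TBQ^{-1}$ has zeros in the first $r$ columns; its dimension is $\binom{v-r+1}2$.
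The second consists of those $Z$ for which $QZ$ is a symmetric $r\times r$ block
followed by zero rows; its dimension is $\binom{r+1}2$. Hence
$$
\dim W\geq\binom{v+1}2-\binom{v-r+1}2-\binom{r+1}2=r(v-r).
$$
If $n$ is even, Lemma~\ref{l:orbit} gives $2m\leq n(2n+1)-n(n+1)=n^2$.
If $n$ is odd, it gives $2m\leq n(2n+1)-(n-1)(n+2)=n^2+2$,
and so $2m\leq n^2+1$ by parity.

(***) Sharpness. Consider the triples of distinct integers from $\{-n,\ldots,n\}$ with
zero sum. They are edge-disjoint, and by Lemma~\ref{l:sum} their union has a unique
decomposition. There are $n$ triples containing $0$.
The others are $\pm\{a,b,-a-b\}$ with $0<a<b$ and $a+b\leq n$,
and there are $2\lfloor (n-1)^2/4\rfloor$ of them.
The total is $\lceil n^2/2\rceil=\tau(2n+1)$.

The vertex $n$ lies in $\lceil n/2\rceil$ of these triples. After deleting it,
$\lceil n^2/2\rceil-\lceil n/2\rceil=\tau(2n)$ triples on $2n$ vertices remain,
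and Lemma~\ref{l:sum} applies again.
\end{proof}

\subsection{Smallest defining sets}

It remains to place almost all of the triples from (***) in a Steiner triple system.
This is done by Wilson's construction (see \cite{LR}), whose short proof we recall.

\begin{Lemma}\label{l:wilson}
Let $v\geq7$ and $v\equiv1,3\pmod 6$. There is a Steiner triple system on
$(\ZZ_{v-2}\setminus\{0\})\cup\{\infty_1,\infty_2,\infty_3\}$
that contains all triples of distinct nonzero residues with zero sum.
\end{Lemma}
\begin{proof}
The number $v-2$ is coprime to $6$, so for $x\neq0$ the residues $x$, $-x$, $-2x$, $-x/2$
are distinct. The zero-sum triples are edge-disjoint and cover all pairs of nonzero residues
except the edges of the cubic graph $\Gamma$ in which $x$ is adjacent to
$-x$, $-2x$, and $-x/2$.

The component of $\Gamma$ containing $x$ is either the cycle $x,-2x,4x,\ldots$ with chords,
or the prism formed by this cycle and its negative.
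In both cases the component has a Hamiltonian cycle, whose length is even since the
component is cubic. So $\Gamma$ splits into three perfect matchings.
Adjoin $\infty_i$ to each edge of the $i$th matching, $i=1,2,3$,
and add the triple $\{\infty_1,\infty_2,\infty_3\}$.
\end{proof}

\begin{Theorem}\label{th:sts}
Let $v\geq7$ and $v\equiv1,3\pmod 6$. Then
$$
\frac{v(v-1)}6-\tau(v)\ \leq\ \sds(v)\ \leq\ \frac{v(v-1)}6-\tau(v)+v-2 .
$$
In particular, $\sds(v)=v^2/24+O(v)$.
\end{Theorem}
\begin{proof}
If $S$ is defining, then $d(K_v-S)=1$, and Theorem~\ref{th:graph} gives
$v(v-1)/6-|S|\leq\tau(v)$. This is the lower bound.

For the upper bound, write $v=2n+3$ and represent the nonzero residues modulo $v-2$ by
$\pm1,\ldots,\pm n$. Let $R$ be the set of triples of distinct numbers from this list
whose sum is zero in $\ZZ$. The system from Lemma~\ref{l:wilson} includes $R$, and by
Lemma~\ref{l:sum} its triples outside $R$ form a defining set.
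By the count in the proof of Theorem~\ref{th:graph}, $|R|=\lceil n^2/2\rceil-n$. Therefore
$$
\tau(v)-|R|=\lceil (n+1)^2/2\rceil-\lceil n^2/2\rceil+n\leq 2n+1=v-2 .
\qedhere
$$
\end{proof}

\end{document}
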